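\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bd}{\mathbb D}
\newcommand{\bc}{\mathbb C}
\newcommand{\ca}{\mathcal A}
\newcommand{\css}{\mathcal S}
\newcommand{\cl}{\mathcal L}
\newcommand{\cg}{\mathcal G}
\newcommand{\ci}{\mathcal I}
\newcommand{\cv}{\mathcal V}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Discrete spectra of complex Jacobi matrices]
{A description of the discrete spectra of complex Jacobi matrices}
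\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<p<\infty$ we prove that the discrete spectra of complex
$\ell^p$-perturbations of the free two-sided Jacobi matrix are exactly the zero
sets of an explicit growth class of analytic functions. Multiplicities are
arbitrary, and the eigenvalues may accumulate at the endpoints of the essential
spectrum. For $p>2$ this gives a necessary and sufficient counting condition and
identifies the weights for which a Lieb--Thirring inequality holds.
\end{abstract}

\maketitle

\section*{Introduction}

Let $J$ be a complex Jacobi matrix with subdiagonal $a_k$, diagonal $b_k$ and
superdiagonal $c_k$. It is \emph{one-sided} if it acts on $\ell^2(\mathbb N)$,
and \emph{two-sided} if it acts on $\ell^2(\mathbb Z)$. The free matrix $J_0$ has
$a_k=c_k=1$, $b_k=0$. Suppose that $J-J_0$ belongs to the Schatten class
$\css_p$, that is, $\{a_k-1\},\{b_k\},\{c_k-1\}\in\ell^p$. Outside $[-2,2]$ the
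spectrum of $J$ is a sequence $\sigma_d(J)$ of eigenvalues, which we repeat
according to algebraic multiplicity. In this paper we find out which sequences
occur. We write
$$
d(\la)=\dist(\la,[-2,2]),\qquad s(\la)=|\la^2-4|^{1/2}.
$$

The known necessary conditions are analogs of the self-adjoint Lieb--Thirring
inequalities of Hundertmark--Simon \cite{hs}. Golinskii--Kupin \cite{gk}
estimated the eigenvalues in sectors at $\pm2$. Borichev--Golinskii--Kupin
\cite{bgk} reached the whole of $\sigma_d(J)$ by applying a Blaschke-type
condition to the perturbation determinant. Their bound was improved by
Hansmann--Katriel \cite{hk}, who estimated $\sum d^{p+\ep}/s$ for $p>1$, and by
Hansmann \cite{ha}, who estimated $\sum d^p$. B\"ogli--\v Stampach \cite{bs}
showed that $\sum d^p/s$ is not controlled by $\|J-J_0\|_p^p$. For $p\ge3/2$,
B\"ogli--Petpradittha \cite{bp} found the optimal correcting factors among
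monotone functions of $d(\la)/\dist(\la,\{\pm2\})$.

In the opposite direction there are examples. Egorova--Golinskii \cite{eg}
studied the possible limit sets of $\sigma_d(J)$. For Schr\"odinger operators,
B\"ogli \cite{bo} and Cuenin \cite{cu} placed eigenvalues close to prescribed
points, using one bump of the potential for each point. These constructions do
not match the necessary conditions. We show that the function-theoretic method of
\cite{bgk} gives the complete answer, provided that growth is measured scale by
scale.

The map $\la=z+1/z$ sends the unit disk $\bd$ onto $\hat\bc\setminus[-2,2]$. Let
$\ca_p$ be the class of analytic functions $f$ on $\bd$ with $f(0)\ne0$ such that
\begin{equation}\label{class}
\log|f(z)|\le(1-|z|)\,L\bigl((1-|z|)|1-z^2|\bigr),\qquad
\int_0^1L(t)\,t^{p-1}dt<\infty,
\end{equation}
for some nonincreasing function $L\ge0$. We denote by $Z_f$ the sequence of zeros
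of $f$, repeated according to multiplicity.

\begin{theorem}\label{t1}
Let $1<p<\infty$, and let $\Lambda$ be a sequence in $\bc\setminus[-2,2]$. The
following are equivalent:
\begin{itemize}
\item[(i)] $\Lambda=\sigma_d(J)$ for a two-sided Jacobi matrix with
$J-J_0\in\css_p$;
\item[(ii)] $\Lambda=\{z+1/z:\ z\in Z_f\}$ for some $f\in\ca_p$.
\end{itemize}
The implication {\rm(i)$\Rightarrow$(ii)} also holds for one-sided matrices. If
{\rm(ii)} holds and $\Lambda$ lies in the closed upper or the closed lower
half-plane, then $J$ can be chosen one-sided.
\end{theorem}

Note that (i) prescribes the whole discrete spectrum, with no extra eigenvalues.
For $p>2$, condition (ii) can be checked by counting. Put
$$
\nu_k(\Lambda)=\sup_{2^{-k-1}<d(\la)\le2^{-k}}
s(\la)\cdot\#\{\mu\in\Lambda:\ |\mu-\la|<d(\la)/2\},\qquad k\ge0 .
$$

\begin{theorem}\label{t2}
Let $p>2$, and let $\Lambda$ have finitely many points with $d(\la)\ge1$. Then
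$\Lambda$ satisfies {\rm(i)} if and only if
\begin{equation}\label{count}
\sum_{k\ge0}2^{-k(p-1)}\nu_k(\Lambda)<\infty .
\end{equation}
For $\Lambda=\sigma_d(J)$, with $J$ one- or two-sided, this sum is at most
$C(p)\|J-J_0\|_p^p$. Condition \eqref{count} is sufficient for {\rm(i)} for every
$p>1$.
\end{theorem}

The supremum in $\nu_k$ means that eigenvalues at the same distance from $[-2,2]$
are produced simultaneously, at the price of the worst disk. The neighborhoods of
$\pm2$ share this price with the rest of the interval.

The main point is the implication (ii)$\Rightarrow$(i). We take the orthogonal
polynomials of a complex weight $e^{-Q}/F$ on an arc above $[-2,2]$. The zeros of
$F$ under the arc become the eigenvalues. The factor $e^{-Q}$ has essential
singularities at $\pm2$, and their phases are chosen so that the $n$-th recurrence
coefficients describe a segment lying slightly \emph{above} the real axis. Under
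this segment an exponentially small factor appears, and it absorbs the growth of
$F$.

Several tools are borrowed. We use the Riemann--Hilbert problem of
Fokas--Its--Kitaev \cite{fik} and the Deift--Zhou method in the form of
\cite{de,dk}; for complex weights see Aptekarev \cite{ap}. Eigenvalues approaching
$\pm2$ nontangentially are inserted by Darboux transformations \cite{bm,gt}. The
lemmas of Section \ref{s1} adapt to the weight \eqref{class} the ideas used by
Linden \cite{li} and Shamoyan \cite{sh} for radial majorants.

Throughout, $c$ and $C$ are positive constants, and $X\asymp Y$ means
$cY\le X\le CY$. Section \ref{s1} contains the function theory. Sections \ref{s2}
and \ref{s3} prove the two implications of Theorem \ref{t1}. In Section \ref{s4}
we deduce Theorem \ref{t2} and apply it to Lieb--Thirring inequalities.

\section{Zeros of functions in $\ca_p$}\label{s1}

Fix $1<\alpha<p<\beta$, with $\alpha>2$ if $p>2$. A positive function $L$ on
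$(0,\infty)$ is \emph{regular} if $t^\alpha L(t)$ is nonincreasing, $t^\beta L(t)$
is nondecreasing, and $\int_0^\infty L(t)t^{p-1}dt<\infty$. For $\ell_j\ge0$ and
$t_j>0$, the function
\begin{equation}\label{reg}
L(t)=\sum_j\ell_j\min\{(t_j/t)^\alpha,(t_j/t)^\beta\}
\end{equation}
has these monotonicity properties, and
$\int_0^\infty L(t)t^{p-1}dt=C(p)\sum_j\ell_jt_j^p$. Taking $t_j=2^{-j}$, we see
that the majorant in \eqref{class} may be assumed regular. For regular $L$ put
$$
\delta(z)=(1-|z|)|1-z^2|,\qquad \psi(z)=(1-|z|)L(\delta(z)).
$$
We have $s=|1-z^2|/|z|$ and $d\asymp\delta(z)/|z|$, see \cite[Section 3]{hk}.
Hence $\psi\asymp dL(d)/s$ on every set $|z|\ge c$.

For $z,\zeta\in\bd$ and $q=|1-\bar\zeta z|$,
\begin{equation}\label{psi1}
\psi(\zeta)\le C\Bigl(\frac q{1-|\zeta|}\Bigr)^{2\beta}
\Bigl(\frac{1-|z|}q\Bigr)^{\alpha-1}\psi(z).
\end{equation}
Indeed, let $\sigma=|1-z^2|+q\asymp|1-\zeta^2|+q$. Then
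$\delta(z)\le(1-|z|)\sigma$ and $\delta(\zeta)\ge c(1-|\zeta|)^2\sigma/q$, and we
compare both $\psi(\zeta)$ and $\psi(z)$ with $qL(q\sigma)$. In particular,
$\psi\ge c\psi(0)$, and $\psi$ changes by a bounded factor on hyperbolic disks of
bounded radius.

Let $\Sigma_\kappa=\{z\in\bd:|1-z^2|\le\kappa(1-|z|)\}$. We shall need the bound
\begin{equation}\label{psi2}
\psi(z')\le C\Bigl(\frac{1-|z|}{1-|z'|}\Bigr)^{1+\ep}\psi(z),\qquad z'\in[0,z],
\end{equation}
with some $\ep>0$. If $p>2$, it holds for all $z$ by \eqref{psi1}, with
$1+\ep=\alpha-1$. For every $p>1$ it holds when $z\in\Sigma_\kappa$, with
$1+\ep=2\alpha-1$, since $\delta(z')\ge(1-|z'|)^2$ and
$\delta(z)\le\kappa(1-|z|)^2$.

Denote by $D_z$ the disk with center $z$ and radius $(1-|z|)/2$, and by
$\langle u\rangle_z$ the mean of $u$ over $D_z$.

\begin{lemma}\label{l1}
Let $\mu$ be a real measure on $\{c_0\le|\zeta|<1\}$, $c_0>0$, with
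$|\mu|(D_z)\le\psi(z)$ for all $z$. Then there is a function $u$ on $\bd$ with
$\Delta u=2\pi\mu$ and $\langle|u|\rangle_z\le C(p,c_0)\psi(z)$.
\end{lemma}

\begin{proof}
Take an integer $m\ge2\beta+1$, let $W(x)=(1-x)\exp(x+\dots+x^m/m)$, and put
$$
u(z)=\int\log\Bigl|W\Bigl(\frac{1-|\zeta|^2}{1-\bar\zeta z}\Bigr)\Bigr|\,d\mu(\zeta).
$$
The argument $x$ of $W$ satisfies $|x|\le2$ and
$1-x=\bar\zeta(\zeta-z)/(1-\bar\zeta z)$. So the mean over $D_z$ of the modulus of
the integrand is at most $C((1-|\zeta|)/|1-\bar\zeta z|)^{m+1}$. By \eqref{psi1}
and \cite[Theorem 1.7]{hkz},
$$
\langle|u|\rangle_z\le C\psi(z)\int_\bd
\frac{(1-|\zeta|)^{m-1-2\beta}(1-|z|)^{\alpha-1}}{|1-\bar\zeta z|^{m-2\beta+\alpha}}
\,dA(\zeta)\le C\psi(z).\qedhere
$$
\end{proof}

If $\mu$ is the counting measure of a sequence $Z$, then $u=\log|f|$ with $f$
analytic and $Z_f=Z$. By subharmonicity, $\log|f|\le C\psi$. The next lemma is a
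partial converse.

\begin{lemma}\label{l2}
Let $f$ be analytic on $\bd$, $|f(0)|=1$, and $\log|f|\le\psi$. Then
$$
\#(Z_f\cap D_z)+\bigl\langle\bigl|\log|f|\bigr|\bigr\rangle_z\le C\psi(z)
$$
for $z\in\Sigma_\kappa$, with $C=C(p,\kappa)$. If $p>2$, this holds for all
$z\in\bd$, with $C=C(p)$.
\end{lemma}

\begin{proof}
If $u\le0$ is subharmonic on $\bd$, the Riesz representation gives
\begin{equation}\label{riesz}
\Delta u(D_w)+\langle|u|\rangle_w\le\frac{C|u(0)|}{1-|w|},\qquad w\in\bd .
\end{equation}
We use the hyperbolic metric $2|dz|/(1-|z|^2)$. Given $T>1$, choose points
$0=z_0,z_1,\dots,z_k=z$ on $[0,z]$ at consecutive distances $T$, except that the
first distance is at most $T$. Let $z_j'$ be a point where $|f|$ is largest in the
closed hyperbolic disk of radius $2$ about $z_j$. Put
$x_j=\max\{0,-\log|f(z_j')|\}$, so that $x_0=0$.

In the hyperbolic disk of radius $T+10$ about $z_j'$ we have
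$\log|f|\le C_T\psi(z_j)$. Map this disk onto $\bd$, sending $z_j'$ to $0$. The
image $w$ of $z_{j+1}$ satisfies $1-|w|\ge ce^{-T}$, and the preimage of $D_w$ is
within distance $2$ of $z_{j+1}$. Thus \eqref{riesz} yields
$$
x_{j+1}\le C_1e^T\bigl(x_j+C_T\psi(z_j)\bigr),
$$
where $C_1$ is absolute. By \eqref{psi2},
$\psi(z_j)\le C_Te^{-(1+\ep)(k-j)T}\psi(z)$. Choosing $T$ with
$e^{\ep T}\ge2C_1$, we obtain $x_k\le C\psi(z)$. One more application of
\eqref{riesz}, in a disk of fixed hyperbolic radius about $z_k'$, proves the
lemma.
\end{proof}

\section{Proof of Theorem \ref{t1}: from a matrix to a function}\label{s2}

Here $J\ne J_0$ is one- or two-sided, and all constants depend only on $p$. Let
$V=J-J_0$, and let $v_j$ be the moduli of the nonzero entries of $V$. Define $L$
by \eqref{reg} with $\ell_j=1$, $t_j=v_j$. Then
\begin{equation}\label{Lnorm}
\int_0^\infty L(t)t^{p-1}dt\le C\|V\|_p^p,\qquad
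\sum_{v_j>t/2}v_j^q\le Ct^qL(t),\quad 1\le q\le\alpha .
\end{equation}
Let $V_t$ be obtained from $V$ by keeping the entries of modulus at most $t$. Then
$\|V_t\|\le3t$, and $R_t=(J_0+V_t-\la)^{-1}$ exists for $d(\la)\ge6t$.

\begin{lemma}\label{l3}
Let $0<t\le1$ and $6t\le d(\la)\le100t$. Let $W$ be obtained from $V$ by keeping
some entries of modulus greater than $t/2$. Then
$\log|\det(I\pm WR_t)|\le C\psi$.
\end{lemma}

\begin{proof}
Put $R_0=(J_0-\la)^{-1}$. The spectral measure of $J_0$ for each basis vector
$e_n$ is at most twice the arcsine measure. So, by \cite[Section 4]{hk},
\begin{equation}\label{res}
(|R_0|^qe_n,e_n)\le C_q\,d^{1-q}/s,\qquad q>1 .
\end{equation}
The entries of $R_0$ are at most $2/s$ in modulus. The identity
$R_t-R_0=-R_0V_t(I+R_0V_t)^{-1}R_0$ and \eqref{res} with $q=2$ show that the
entries of $R_t$ are at most $C/s$. Hence $|\tr WR_t|\le CtL(t)/s\le C\psi$.

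As in \cite{hk}, write $W=X^{1/2}W'X^{1/2}$, where $X$ is diagonal and $X_{nn}$ is
the largest modulus of an entry in row $n$ or column $n$ of $W$. Then
$\|W'\|\le3$. Also, $R_t=|R_0|^{1/2}R'|R_0|^{1/2}$ with $\|R'\|\le2$. Put
$q=\min\{\alpha,2\}$ and $K=W'X^{1/2}R_tX^{1/2}$. By the H\"older and
Araki--Lieb--Thirring inequalities, \eqref{Lnorm} and \eqref{res},
$$
\|K\|_q^q\le C\bigl\|X^{1/2}|R_0|^{1/2}\bigr\|_{2q}^{2q}
\le C\tr(X^q|R_0|^q)\le C\psi .
$$
Since $\log|(1+x)e^{-x}|\le C|x|^q$ for $x\in\bc$, Weyl's inequality gives
$$
\log|\det(I\pm WR_t)|=\log|\det(I\pm K)|\le|\tr WR_t|+C\|K\|_q^q\le C\psi.\qedhere
$$
\end{proof}

\begin{proof}[Proof of {\rm(i)$\Rightarrow$(ii)}]
The function $u_t=\det(I+(V-V_t)R_t)$ is analytic for $d>6t$ and equals $1$ at
infinity. Its zeros are the eigenvalues of $J$ in this region, with their
multiplicities \cite[Ch.~IV]{gkr}. Moreover,
$$
u_{t/2}/u_t=\det(I+(V_t-V_{t/2})R_{t/2}),\qquad
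u_t/u_{t/2}=\det(I-(V_t-V_{t/2})R_t).
$$
So $H_t=\log|u_{t/2}/u_t|$ is harmonic. By Lemma \ref{l3}, for $t\le1$,
$$
\log|u_t|\le C\psi,\qquad |H_t|\le C\psi,\qquad 6t<d<50t .
$$
Take smooth functions $0\le\chi_t\le1$ with $\chi_t=0$ for $d\le8t$, $\chi_t=1$ for
$d\ge12t$, and $|\nabla^j\chi_t|\le Ct^{-j}$, $j=1,2$. Set $U=\log|u_1|$ for
$d>12$, and
$$
U=\log|u_{t/2}|-\chi_tH_t\quad\text{for }6t<d<16t,\qquad t=1,\tfrac12,\tfrac14,\dots
$$
These definitions agree on the overlaps. Regard $U$ as a function on $\bd$. Then
$U(0)=0$ and $U\le C\psi$; for $d>12$ the latter follows from the maximum
principle.

Let $\mu_J$ be the counting measure of the preimage of $\sigma_d(J)$. The gradient
estimate for $H_t$ gives $\Delta U=2\pi(\mu_J+\mu)$, where $\mu$ is supported in
$\{d\le12\}$ and $|\mu|(D_z)\le C\psi(z)$. Let $u$ be the function provided by
Lemma \ref{l1} for $\mu$. It is harmonic near $0$, so $|u(0)|\le C\psi(0)$. Now
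$U-u+u(0)=\log|f|$, where $f$ is analytic and has the required zeros. By
subharmonicity,
\begin{equation}\label{quant}
|f(0)|=1,\qquad \log|f|\le C\psi .
\end{equation}
Thus $f\in\ca_p$.
\end{proof}

\section{Proof of Theorem \ref{t1}: from a function to a matrix}\label{s3}

A linear functional $\cl$ on polynomials is \emph{quasi-definite} if none of its
Hankel determinants vanishes. Its monic orthogonal polynomials then satisfy
\begin{equation}\label{rec}
\pi_{n+1}=(\la-b_n)\pi_n-a_n\pi_{n-1},\qquad a_n\ne0 .
\end{equation}
Let $J_\cl$ be the one-sided matrix with diagonal $b_0,b_1,\dots$, subdiagonal
$a_1,a_2,\dots$, and ones on the superdiagonal. Call $\cl$ \emph{admissible} if it
is quasi-definite and $J_\cl-J_0\in\css_p$. In this case
$$
m_\cl(\la)=-\sum_{k\ge0}\cl(x^k)\la^{-k-1}=\cl(1)\,((J_\cl-\la)^{-1}e_0,e_0)
$$
extends meromorphically to $\bc\setminus[-2,2]$. The vector $e_0$ is cyclic for
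$J_\cl$ and its transpose, and the eigenvalues are geometrically simple. Therefore
\emph{the poles of $m_\cl$, repeated according to their orders, form
$\sigma_d(J_\cl)$}; see also \cite{be}.

We shall use the coordinates
$$
\xi=\frac{2+\la}{2-\la},\qquad \vt=\arg\xi\in(-\pi,\pi],\qquad
r=\min\{|\xi|,|\xi|^{-1}\}.
$$
The interval $(-2,2)$ becomes the positive half-axis, and $\la=\infty$ becomes
$\xi=-1$. Since $-\xi=(1+z)^2/(1-z)^2$,
\begin{equation}\label{angle}
1-|z|^2=|1-z^2|\sin(|\vt|/2).
\end{equation}
Put $\gamma=1/(10p)$. We call $\{0<\vt<4\gamma\}$ the \emph{lens}, and
$\{\gamma/2\le\vt\le3\gamma\}$ the \emph{band}. In the lens,
$|1-z^2|\asymp\sqrt r$ and $\psi\asymp\vt\sqrt r\,L(\vt r)$.

\begin{proposition}\label{p1}
Let $L$ be regular. Let $F$ be analytic in the lens, with no zeros for
$\vt>\gamma/4$, and suppose that
$$
\log|F|\le\vt\sqrt r\,L(\vt r)\ \text{ in the lens},\qquad
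|\log F|\le\sqrt r\,L(r)\ \text{ in the band}.
$$
Then there is an admissible functional $\cl$ such that $\sigma_d(J_\cl)$ is the
sequence of zeros of $F$.
\end{proposition}

\begin{proof}
\emph{Step 1. The weight.} The numbers $m_j=e^{-jp}L(e^{-j})$, $j\ge0$, are
summable. Choose $\ep_j$ strictly decreasing to $0$, with
$\ep_0\le\min\{1,p-1\}/10$ and $\sum m_j\ep_j^{-2}<\infty$. Put
$$
M(x)=\sum_{j\ge0}\frac{m_j}{\ep_j}
\Bigl(\frac1{\cosh\ep_j(x-j)}+\frac1{\cosh\ep_j(x+j)}\Bigr),\qquad|\im x|\le1 .
$$
This function is even, analytic, and integrable on $\mathbb R$, where
$|M'/M|\le\ep_0$. The $j$-th term has argument $O(\ep_j)$ and logarithmic
derivative $O(\ep_j)$. Any finite number of terms is negligible as
$|\re x|\to\infty$, so $M'/M\to0$. Consequently $L_1(t)=t^{-p}M(\log t)$ satisfies
\begin{equation}\label{L1}
\int_0^1L_1(t)t^{p-1}dt<\infty,\quad L=o(L_1)\ \ (t\to0),\quad
t^{(p+1)/2}L_1(t)\ \text{decreases},
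\end{equation}
and $L_1(2t)\asymp L_1(t)$. Let $\rho=p-1/2$, $N(r)=\sqrt r\,L_1(r)$, and
$$
Q=M(\log\xi)\bigl(e^{i\gamma p}\xi^{-\rho}+e^{-i\gamma p}\xi^{\rho}\bigr),\qquad
w=e^{-Q}/F .
$$
In the lens, $|Q|\le CN(r)$. In the band, $w=e^{-\cv}$ with $\cv=Q+\log F$. There
$\log F=o(N(r))$ and $\re\cv\ge N(r)/2$ as $r\to0$.

Let $\Gamma$ be the arc $\vt=\gamma$, oriented from $-2$ to $2$, and let
$\cl(P)=\int_\Gamma Pw\,d\la$. We may assume that $\cl$ is quasi-definite. Indeed,
the $n$-th Hankel determinant of $e^{t\la}w$ is the Wronskian of the entire
function $t\mapsto\int_\Gamma e^{t\la}w\,d\la$ and its first $n-1$ derivatives. If
it vanished identically, all moments of $Pw$ would vanish for some polynomial
$P\ne0$. The Cauchy integral of $Pw$ would then be zero off $\Gamma$, which is
impossible. So it suffices to replace $F$ by $Fe^{-t\la}$, with $t$ outside a
countable set, and to multiply $L$ by a constant.

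The function $m_\cl(\la)=\int_\Gamma(\mu-\la)^{-1}w(\mu)\,d\mu$ continues from
above into the region between $\Gamma$ and $[-2,2]$, where it acquires the term
$2\pi iw(\la)$. Its poles in $\bc\setminus[-2,2]$ are therefore the zeros of $F$.
It remains to prove that $\{a_n-1\},\{b_n\}\in\ell^p$.

\medskip
\emph{Step 2. The endpoints.} For $\re y>0$ define
\begin{equation}\label{I}
\ci(y)=\frac1\pi\int_1^\infty\frac{y^{-\rho}-x^{-\rho}}{x-y}\frac{dx}{\sqrt{x-1}}
=\frac\rho\pi\int_1^\infty\!\!\int_0^1
\frac{dt\,dx}{(ty+(1-t)x)^{\rho+1}\sqrt{x-1}} .
\end{equation}
On the positive axis, $\ci>0$ and $\ci'<0$. For large $n$ define $h=h_n$ by
$\ci(1)L_1(h)=4n$. By \eqref{L1},
\begin{equation}\label{h}
\sum_nh_n^p<\infty,\qquad nh\ge c\,n^{(p-1)/(p+1)},\qquad N(h)\asymp n\sqrt h .
\end{equation}
For $u,v$ in a small fixed disk about $1$, put $A=he^{i\gamma}u$ and
$B=he^{-i\gamma}v$. In the $\xi$-plane, let $\ell$ be the arc from $A$ to $1/B$
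which is straight in the variable $\log\xi$. It lies in the band. The two
\emph{tails} are the radial segments from $0$ to $A$ and from $1/B$ to $\infty$.

On the complement of $\ell$ take the branches of
$$
S=\sqrt{(A-\xi)(1-B\xi)},\qquad X=\sqrt{\frac{(A-\xi)(1+B)}{(1+A)(1-B\xi)}}
$$
which are close to $1$ at $\xi=-1$. Let $S_+$ be the boundary value from above, and
put $T=iS_+=\sqrt{(\xi-A)(1-B\xi)}$ on $\ell$. Define
$$
g(\xi)=\frac{S(\xi)}{2\pi}\int_\ell\frac{\cv(\mu)\,d\mu}{T(\mu)(\mu-\xi)},\qquad
\Phi=\frac{1+X}{1-X},\qquad G=e^g\Phi^n,\qquad K=\frac1{wG^2}.
$$
Here $g$ is the bounded analytic function on $\hat\bc\setminus\ell$ with
$g_++g_-=\cv$. The function $\Phi$ has no zeros, its only pole is a simple one at
$\la=\infty$, and $\Phi_+\Phi_-=1$. Thus $G_+G_-=1/w$ and $K_+K_-=1$ on $\ell$. It
is essential that \emph{$K=Fe^QG^{-2}$ is analytic in the whole lens off $\ell$},
although $w$ has poles.

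The reflection $\xi\mapsto1/\bar\xi$, combined with complex conjugation of
functions, preserves $Q$ and the hypotheses on $F$, and it exchanges the ends of
$\ell$. So in all estimates we may assume $|\xi|\le1$.

By \eqref{L1}, for $2\le\Theta\le1/h$,
\begin{equation}\label{tail}
\int_\ell\frac{|\cv|\,|d\mu|}{|T|\max\{1,|\mu|\}}\le Cnh,\qquad
\int_{\ell\cap\{r\ge\Theta h\}}\frac{|\cv|\,|d\mu|}{|T|\max\{1,|\mu|\}}
\le\frac{Cnh}{\Theta^{(p-1)/2}} .
\end{equation}
Put $\xi=Ay$ and let $n\to\infty$. Since $M'/M\to0$,
\begin{equation}\label{lim1}
\frac{Q(Ay)}{4n\sqrt A}\to\frac{u^{-p}y^{-\rho}}{\ci(1)},\qquad
\frac{2n\log\Phi(Ay)}{4n\sqrt A}\to\sqrt{1-y},
\end{equation}
and in the band the first relation also holds for $\cv$. In the variable $y$, the
arc $\ell$ tends locally to $[1,\infty)$. The first bound in \eqref{tail} shows
that the part $|\mu|\ge\Theta h$ of the integral defining $g(Ay)$ contributes
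$O(n\sqrt h/\Theta)$. Hence, locally uniformly off $[1,\infty)$,
\begin{equation}\label{lim2}
\frac{2g(Ay)}{4n\sqrt A}\to
\frac{u^{-p}\sqrt{1-y}}{\pi\ci(1)}\int_1^\infty\frac{x^{-\rho}dx}{\sqrt{x-1}\,(x-y)}.
\end{equation}
For $\re y>0$ the limit equals $u^{-p}(y^{-\rho}-\sqrt{1-y}\,\ci(y))/\ci(1)$.

Since $g=1/2$ when $\cv=1$, in the band we have
$$
\cv(\xi)-2g(\xi)=\frac{S(\xi)}\pi\int_\ell
\frac{\cv(\xi)-\cv(\mu)}{\mu-\xi}\,\frac{d\mu}{T(\mu)} .
$$
The integral is analytic across $\ell$, and $\log\Phi$ is an odd analytic function
of $X$ near $X=0$. Therefore, in a small fixed disk about $y=1$,
\begin{equation}\label{Xi}
K=e^\Xi,\qquad \Xi=4n\sqrt A\,\sqrt{1-y}\,H_n(y),
\end{equation}
where $H_n$ is analytic in $y,u,v$. By \eqref{lim1}, \eqref{lim2} and the maximum
principle, $H_n(y)\to u^{-p}\ci(y)/\ci(1)-1$ uniformly.

We impose the condition $H_n(1)=0$ and the corresponding condition at $1/B$, where
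$\log(-\Phi)$ replaces $\log\Phi$. These two analytic equations converge to
$u^{-p}=1$ and $v^{-p}=1$. So for large $n$ they have a solution
$(u_n,v_n)\to(1,1)$, which we fix from now on.

\medskip
\emph{Step 3. Estimates of $K$.} We join $A$ to $1/B$ by two \emph{lips}. Each
starts along the circle $|\xi|=|A|$ and ends along the circle $|\xi|=1/|B|$.
Between the circles, the upper and the lower lip are given by
$$
\vt=2\gamma\qquad\text{and}\qquad
\vt=\frac\gamma{10}\Bigl(\frac{|A|}{|\xi|}+|B||\xi|\Bigr),
$$
respectively. On the lower lip $\vt r\asymp h$, and this lip may pass through the
zeros of $F$. Fix a small $\eta>0$, and let $O_-$ and $O_+$ be the disks
$|\xi/A-1|<\eta$ and $|1/(B\xi)-1|<\eta$. We claim that outside these disks, for
large $n$,
\begin{equation}\label{small}
|K|\le e^{-cnh}\ \text{ on the lips},\qquad |K|^{-1}\le e^{-cnh}\ \text{ on the tails}.
\end{equation}
It suffices to check this along sequences of points $\xi=Ay$, $|\xi|\le1$, for
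which $y$ has a finite or infinite limit.

On the tail, if $y\to0$, then \eqref{lim1} and \eqref{lim2} give
$\log|K|\ge N(r)/2-CN(h)$, and $N(r)/N(h)\to\infty$. If the limit $y$ is in
$(0,1)$, then
$$
\frac{\log|K|}{4n\sqrt h}\to\cos(\gamma/2)\sqrt{1-y}\,
\Bigl(\frac{\ci(y)}{\ci(1)}-1\Bigr)>0 .
$$

Consider the lips. From now on the upper sign refers to the upper lip. Suppose
first that $y$ has a finite limit. Then $\log|F|\le o(n\sqrt h)$, and
\eqref{lim1}, \eqref{lim2} give
$$
\log|K|\le\mp4n\im\bigl(\sqrt\xi\,E(y)\bigr)+o(n\sqrt h),\qquad
E(y)=\sqrt{1-\frac1y}\,\Bigl(1-\frac{\ci(y)}{\ci(1)}\Bigr).
$$
Let $|y|\ge1$ and $0<\arg y\le\gamma$. By \eqref{I}, $\im\ci(y)<0$, and the
argument of $-\ci'$ on the segment $[1,y]$ lies in $[-(\rho+2)\gamma,0]$. It
follows that
$$
0<\arg(\ci(1)-\ci(y))\le\arg(y-1)\le\pi/2+\gamma .
$$
Hence $E(y)\ne0$ and
$$
\frac{\sin\arg y}{4|y|}\le\frac12\arg\Bigl(1-\frac1y\Bigr)\le\arg E(y)
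\le\frac{3\pi}4+\gamma .
$$
Also $E(\bar y)=\overline{E(y)}$. We apply this at the limit point.
\begin{itemize}
\item[--] On the upper lip, $0<\arg(\sqrt\xi\,E)\le3\pi/4+2\gamma<\pi$.
\item[--] On the circular part of the lower lip, $|y|=1$, so
$\arg E\le-(\pi-\gamma)/4$, while $\arg\sqrt\xi\le\gamma/2$.
\item[--] On the rest of the lower lip, $\arg E\le-\sin(0.9\gamma)/(4|y|)$, while
$\arg\sqrt\xi=\gamma/(20|y|)$.
\end{itemize}
In the last two cases $-\pi<\arg(\sqrt\xi\,E)<0$. Thus $\log|K|\le-cn\sqrt h$ in
all three cases.

Now let $|y|\to\infty$, that is, $r/h\to\infty$. Then
$S(\xi)=\mp i\sqrt\xi\,(1+o(1))$, and $|\mu-\xi|\ge cr\max\{1,|\mu|\}$ on $\ell$.
By the second bound in \eqref{tail}, only the two ends of $\ell$ contribute to the
main term of $g$. There we substitute $\mu=Ax$ and $\mu=1/(Bx)$, and use
\eqref{lim1} and its reflection. This gives
$$
2g=\mp4inC_1\Bigl(B\sqrt\xi-\frac A{\sqrt\xi}\Bigr)+o\Bigl(\frac{nh}{\sqrt r}\Bigr),
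\qquad C_1=\frac1{\pi\ci(1)}\int_1^\infty\frac{x^{-\rho}dx}{\sqrt{x-1}}>0 .
$$
The last integral converges because $p>1$. Next,
$$
X=\mp i\sqrt\xi\,\Bigl(1+\frac{1+\xi}2\Bigl(B-\frac A\xi\Bigr)+O(h^2/r^2)\Bigr),
\qquad\log\Phi=2\operatorname{artanh}X .
$$
By \eqref{L1}, $|Q|\le CN(r)=o(nh/\sqrt r)$. Likewise $\log|F|\le o(nh/\sqrt r)$;
on the lower lip this follows from $\vt r\asymp h$ and $L=o(L_1)$. Altogether,
$$
\log|K|\le\mp4n\im\Bigl[\arctan\sqrt\xi+\Bigl(C_1+\frac12\Bigr)
\Bigl(B\sqrt\xi-\frac A{\sqrt\xi}\Bigr)\Bigr]+o\Bigl(\frac{nh}{\sqrt r}\Bigr).
$$
On the upper lip, $\im\arctan\sqrt\xi\ge c\sqrt r$, and this dominates
$h/\sqrt r$. On the lower lip $\vt\to0$, and
\begin{gather*}
\im\arctan\sqrt\xi\le\frac{\vt\sqrt r}2\le(1+o(1))\frac{\gamma h}{10\sqrt r},\\
\im\Bigl(B\sqrt\xi-\frac A{\sqrt\xi}\Bigr)\le-(1+o(1))\frac{h\sin\gamma}{\sqrt r}.
\end{gather*}
On both lips we get $\log|K|\le-cnh/\sqrt r$. This proves \eqref{small}.

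\medskip
\emph{Step 4. The recurrence coefficients.} Return to the variable $\la$, and let
$\la_-,\la_+$ be the ends of $\ell$. Then $\la_\pm=\pm2+O(h)$, and the disks
$O_\pm$ have radii comparable to $h$. Deform $\Gamma$ within the band into the
union of $\ell$ and the tails. This does not change $\cl$. Put
$\mathcal C\phi(\la)=\frac1{2\pi i}\int(\mu-\la)^{-1}\phi(\mu)\,d\mu$ on this
contour, and
$$
Y=\begin{pmatrix}\pi_n&\mathcal C(\pi_nw)\\
k_n\pi_{n-1}&k_n\mathcal C(\pi_{n-1}w)\end{pmatrix},\qquad
k_n=-\frac{2\pi i}{\cl(\pi_{n-1}^2)},\qquad\sigma_3=\mat100{-1}.
$$
By \cite{fik}, $Y_+=Y_-\mat1w01$ and
$Y\la^{-n\sigma_3}=I+Y_1/\la+Y_2/\la^2+\cdots$, and
\begin{equation}\label{coef}
a_n=(Y_1)_{12}(Y_1)_{21},\qquad b_n=\frac{(Y_2)_{12}}{(Y_1)_{12}}-(Y_1)_{22}.
\end{equation}
These two expressions do not change if the series is conjugated by a constant
diagonal matrix, or multiplied on the right by a diagonal series $I+O(1/\la)$. So,
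with $G_0=\lim_{\la\to\infty}G/\la^n$, they can be read off from
$G_0^{\sigma_3}YG^{-\sigma_3}$. The jump of this matrix on $\ell$ is
$$
\begin{pmatrix}K_+&1\\0&K_-\end{pmatrix}=
\begin{pmatrix}1&0\\K_-&1\end{pmatrix}
\begin{pmatrix}0&1\\-1&0\end{pmatrix}
\begin{pmatrix}1&0\\K_+&1\end{pmatrix}.
$$
Multiply it on the right by $\mat10{-K}1$ between $\ell$ and the upper lip, and by
$\mat10K1$ between $\ell$ and the lower lip. As $K$ has no poles, the resulting
matrix $Z$ is bounded and piecewise analytic, with $Z(\infty)=I$. Its jumps are
$$
\mat01{-1}0\ \text{on }\ell,\qquad\mat10K1\ \text{on the lips},\qquad
\mat1{1/K}01\ \text{on the tails}.
$$

The jump on $\ell$ is reproduced by
$$
P_\infty=\frac12\begin{pmatrix}\varkappa+\varkappa^{-1}&-i(\varkappa-\varkappa^{-1})\\
i(\varkappa-\varkappa^{-1})&\varkappa+\varkappa^{-1}\end{pmatrix},\qquad
\varkappa=\Bigl(\frac{\la-\la_+}{\la-\la_-}\Bigr)^{1/4},
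$$
and $\|P_\infty^{\pm1}\|\le Ch^{-1/4}$ outside $O_\pm$.

In $O_-$ we use \eqref{Xi}. Since $H_n(1)=0$ and
$H_n'(1)\to\ci'(1)/\ci(1)<0$, we have $\Xi=\frac43\zeta^{3/2}$, where $\zeta$ is a
conformal coordinate and $|\zeta|^{3/2}\asymp n\sqrt h$ on $\partial O_-$. If
$\eta$ is small, then $\arg\zeta-\gamma/3$ is close to $0$ on the tail, to
$\pm\pi/2$ on the lips, and to $\pi$ on $\ell$. The same holds in $O_+$, by
reflection.

This is the setting of the Airy parametrix \cite[Section 7.6]{de}, \cite{dk}. That
construction gives a bounded matrix $P$ in each disk, with the same jumps as $Z$,
such that $P=(I+P_\infty\,O(\zeta^{-3/2})P_\infty^{-1})P_\infty$ on the boundary.
The model solution is piecewise entire, so its rays may be moved within the sectors
where the jumps decay. Consequently
$$
PP_\infty^{-1}=I+O\bigl(1/(nh)\bigr)\quad\text{on }\partial O_\pm .
$$

Put $R=ZP^{-1}$ in the disks and $R=ZP_\infty^{-1}$ outside. Its jump $I+W$ is
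supported on $\partial O_\pm$ and on the parts of the lips and tails outside the
disks. By \eqref{h} and \eqref{small},
$$
\|W\|_{L^\infty}\le\frac C{nh}\to0,\qquad\|W\|_{L^1}\le\frac Cn .
$$
This contour consists of a bounded number of arcs, and its length in any disk is at
most a fixed multiple of the radius. By David's theorem \cite{da}, the Cauchy
projections are bounded in $L^2$ uniformly in $n$. The equation
$R=I+\frac1{2\pi i}\int(\mu-\la)^{-1}R_-W\,d\mu$ then gives
$\|R_--I\|_{L^2}\le C\|W\|_{L^2}$. So the coefficients of $\la^{-1}$ and $\la^{-2}$
in $R$ are $O(\|W\|_{L^1}+\|W\|_{L^2}^2)=O(1/n)$. Applying \eqref{coef} to
$Z=RP_\infty$, we find
$$
a_n=\Bigl(\frac{\la_+-\la_-}4\Bigr)^2+O(1/n),\qquad
b_n=\frac{\la_++\la_-}2+O(1/n).
$$
Hence $|a_n-1|+|b_n|\le Ch_n$, and \eqref{h} finishes the proof.
\end{proof}

The remaining eigenvalues are inserted one at a time. For $0<|z|<1$ put
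$$
\tau_j^*(z)=\frac{z+z^{-2j-1}}{1+z^{-2j}},\qquad j\in\mathbb Z .
$$
These numbers are nonzero, and they tend exponentially to $z^{\mp1}$ as
$j\to\pm\infty$. Let $V_z$ be the two-sided matrix with diagonal
$\tau^*_{j+1}-\tau^*_j$, subdiagonal $\tau^*_j/\tau^*_{j-1}-1$, and no other
entries. Let $V_z^{(k)}$ be its shift by $k$, restricted to the indices $n\ge0$.

If $z\in\Sigma_\kappa$ is close to $\pm1$, then $z^{-2}=e^\omega$ with
$\re\omega\asymp|\omega|\asymp|1-z^2|$. Hence
$|1+e^{j\omega}|\ge c\max\{1,|e^{j\omega}|\}$ and
$|\tau^*_{j+1}-\tau^*_j|\le C|\omega|^2e^{-|j|\re\omega}$. Therefore
\begin{equation}\label{sol}
\|V_z\|_p^p\le C(p,\kappa)\,|1-z^2|^{2p-1}.
\end{equation}

\begin{lemma}\label{l4}
Let $\cl$ be admissible, and let $\la_0=z_0+1/z_0$, $0<|z_0|<1$. For large $k$
there are admissible functionals $\cl_k$ such that $\sigma_d(J_{\cl_k})$ is
$\sigma_d(J_\cl)$ with one copy of $\la_0$ added, and
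$$
\bigl\|J_{\cl_k}-J_\cl-V_{z_0}^{(k)}\bigr\|_p\to0,\qquad k\to\infty .
$$
\end{lemma}

\begin{proof}
We first record a property of any admissible functional. For $\la$ near $\la_0$,
the ratios $\tau_n=x_{n+1}/x_n$ of a solution of \eqref{rec} satisfy
$\tau_n+a_n/\tau_{n-1}=\la-b_n$. For large $n$ this recursion is a contraction near
$z$ when run backwards, and near $1/z$ when run forwards. So there are solutions
$x_n^\pm(\la)$, $n\ge n_0$, analytic near $\la_0$, with $x^\pm_{n_0}=1$ and with
ratios satisfying
\begin{equation}\label{ratio}
|\tau_n^--z|+|\tau_n^+-1/z|\le\eta_n,\qquad\{\eta_n\}\in\ell^p,
\end{equation}
uniformly in $\la$. By increasing $n_0$ we ensure that
$|\tau_n^+/\tau_n^-|\ge1+c$.

Consider the Geronimus transform
$$
\cg(P)=\cl\Bigl(\frac{P(x)-P(\la_0)}{x-\la_0}\Bigr)+tP(\la_0),\qquad
m_\cg(\la)=\frac{m_\cl(\la)-t}{\la-\la_0}.
$$
The sequence $y_n=\cg(\pi_n)$ solves \eqref{rec} at $\la_0$ for $n\ge1$. For $t$
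outside a countable set, it has no zeros, it is not proportional to $x^-$, and
$t\ne m_\cl(\la_0)$. Fix such a $t$, and put $\sigma_n=y_n/y_{n-1}$. Then $\cg$ is
quasi-definite, with orthogonal polynomials $\pi_n^\cg=\pi_n-\sigma_n\pi_{n-1}$,
and
$$
b_n^\cg=b_n+\sigma_{n+1}-\sigma_n,\qquad
a_n^\cg=a_{n-1}\sigma_n/\sigma_{n-1},\qquad n\ge2 .
$$
By \eqref{ratio}, $\{\sigma_n-1/z_0\}\in\ell^p$, so $\cg$ is admissible. The poles
of $m_\cg$ are those of $m_\cl$, with the order at $\la_0$ raised by one.

Next consider the Christoffel transform $\cg_\mu(P)=\cg((x-\mu)P)$, and note that
$\cg_{\la_0}=\cl$. If $\mu\ne\la_0$ is close to $\la_0$, then
$m_{\cg_\mu}=t+(\la-\mu)m_\cg$ has the same poles as $m_\cg$. The functional
$\cg_\mu$ is quasi-definite exactly when $\pi^\cg_n(\mu)\ne0$ for all $n$. Its
recurrence coefficients are then
\begin{equation}\label{chr}
b^\cg_{n+1}+\tau_{n+1}-\tau_n\quad\text{and}\quad a_n^\cg\,\tau_n/\tau_{n-1},
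\qquad\tau_n=\pi^\cg_{n+1}(\mu)/\pi^\cg_n(\mu).
\end{equation}
For the formulas for both transforms see \cite{bm}.

From now on $x^\pm$ are the solutions associated with $\cg$. Write
$\pi_n^\cg=C_-x_n^-+C_+x_n^+$. Since $\la_0$ is an isolated eigenvalue of $J_\cg$,
the function $C_+$ has an isolated zero at $\la_0$, and $C_-(\la_0)\ne0$. Put
$q_n=C_+x_n^+/(C_-x_n^-)$. As $x_k^-/x_k^+\to0$ uniformly, Hurwitz's theorem gives
points $\mu_k\to\la_0$, $\mu_k\ne\la_0$, with $q_k(\mu_k)=1$. At $\mu_k$ the
numbers $|q_n|$ increase geometrically. So $|1+q_n|\ge c\max\{1,|q_n|\}$, and
$$
\tau_n=\frac{\tau_n^-+q_n\tau_n^+}{1+q_n},\qquad n\ge n_0 .
$$
In particular, $\pi_n^\cg(\mu_k)\ne0$ for $n\ge n_0$. For $n<n_0$ this holds by
continuity, because $\cg_{\la_0}$ is quasi-definite. Put $\cl_k=\cg_{\mu_k}$ and
$z_k=z(\mu_k)$.

The difference between $q_n/(1+q_n)$ and $z_k^{-2(n-k)}/(1+z_k^{-2(n-k)})$ is
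$O(e^{-c|n-k|})$. It tends to zero when $n-k$ is fixed and $k\to\infty$. Hence, for
fixed $n_1\ge n_0$,
$$
\limsup_{k\to\infty}\sum_{n\ge n_1}|\tau_n-\tau^*_{n-k}(z_k)|^p
\le C\sum_{n\ge n_1}\eta_n^p .
$$
By \eqref{chr}, $\cl_k$ is admissible, and the entries of
$J_{\cl_k}-J_0-V^{(k)}_{z_k}$ with $n>n_1$ are small in $\ell^p$ when $n_1$ and then
$k$ are large. The entries of $J_\cl-J_0$ with $n>n_1$ are small as well. For
$n\le n_1$ the entries of $J_{\cl_k}$ converge to those of $J_\cl$, and the entries
of $V^{(k)}_{z_k}$ tend to zero. Finally, $V_{z_k}\to V_{z_0}$ in $\css_p$. The
lemma follows.
\end{proof}

\begin{proof}[Proof of {\rm(ii)$\Rightarrow$(i)}]
We may assume that $|f(0)|=1$ and $\log|f|\le\psi$, with $L$ regular. Split $Z_f$
into three parts: $Z^\pm$ consists of the zeros with $0<\pm\vt\le\gamma/4$, and
$Z^0$ of the others. By \eqref{angle}, $Z^0$ lies in some $\Sigma_\kappa$. Lemma
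\ref{l2} gives $\#(Z^0\cap D_z)\le C\psi(z)$ for all $z$. The part of
$\Sigma_\kappa$ where $1-|z|\asymp2^{-k}$ is covered by a bounded number of disks
$D_z$, and $\psi\asymp2^{-k}L(4^{-k})$ there. So
\begin{equation}\label{stolz}
\sum_{z\in Z^0}|1-z^2|^{2p-1}\le C\sum_k4^{-kp}L(4^{-k})<\infty .
\end{equation}

Lemma \ref{l1} provides an analytic $f_0$ with $Z_{f_0}=Z^0$ and
$\langle|\log|f_0||\rangle_z\le C\psi(z)$. Put $F=f/f_0$. Then $\log|F|\le C\psi$
by subharmonicity. For $\gamma/4<\vt<4\gamma$ the function $\log|F|$ is harmonic,
and by Lemma \ref{l2} the local means of its modulus are at most $C\psi$. Hence
$|\xi\,d(\log F)/d\xi|\le C\sqrt r\,L(r)$ in the band. Integration gives
$|\log F|\le C\sqrt r\,L(r)$ there.

Proposition \ref{p1} now yields a one-sided matrix $J^+$ whose discrete spectrum is
the image of $Z^+$. Applying it to $\overline{F(\bar z)}$ and conjugating, we get a
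one-sided matrix $J^-$ for $Z^-$.

We add the images of the points $z_1,z_2,\dots$ of $Z^0$ to the spectrum of $J^+$
successively, by Lemma \ref{l4}. At the $j$-th step, truncate $V_{z_j}$ to a
finitely supported matrix, with an error at most $2^{-j}$ in $\css_p$. Take the
shift so large that the error in Lemma \ref{l4} is at most $2^{-j}$, and that the
shifted truncation lies to the right of all the previous ones. By \eqref{sol} and
\eqref{stolz}, the resulting matrices converge in $J_0+\css_p$ to a matrix
$\tilde J$. Their regularized perturbation determinants converge locally uniformly,
and on each compact subset of $\bc\setminus[-2,2]$ their zeros eventually do not
change. By Hurwitz's theorem, $\sigma_d(\tilde J)$ is the image of $Z^+\cup Z^0$.

If $\Lambda$ lies in the closed upper half-plane, then $Z^-$ is empty, and
$\tilde J$ is the required one-sided matrix. The lower half-plane is treated by
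conjugation. In general, place $\tilde J$ on the nonnegative integers and the
reflection of $J^-$ on the negative integers. Their direct sum is a two-sided
Jacobi matrix in $J_0+\css_p$ with discrete spectrum $\Lambda$.
\end{proof}

\section{Applications to Lieb--Thirring inequalities}\label{s4}

\begin{proof}[Proof of Theorem \ref{t2}]
For $d(\la)\le1$, the preimage of the disk $|\mu-\la|<d(\la)/2$ is covered by a
bounded number of disks $D_z$ on which $\psi\asymp dL(d)/s$, and conversely. Let
$p>2$ and $\Lambda=\sigma_d(J)$. By \eqref{quant} and Lemma \ref{l2},
$\nu_k(\Lambda)\le C2^{-k}L(2^{-k})$. Summing and using \eqref{Lnorm}, we bound the
sum in \eqref{count} by $C\|J-J_0\|_p^p$.

Conversely, let $p>1$ and assume \eqref{count}. Define $L$ by \eqref{reg} with
$t_k=2^{-k}$ and $\ell_k=1+2^k\nu_k(\Lambda)$. Then $L$ is regular, and the preimage
$Z$ of $\Lambda$ satisfies $\#(Z\cap D_z)\le C\psi(z)$. By Lemma \ref{l1}, $Z=Z_f$
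for some $f\in\ca_p$, and Theorem \ref{t1} applies.
\end{proof}

A description of all spectra tells us which eigenvalue sums are finite. Let
$\varphi$ be a positive continuous function on $\{0<d(\la)\le1\}$ such that
$\varphi(\mu)\asymp\varphi(\la)$ whenever $|\mu-\la|\le d(\la)/2$.

\begin{theorem}\label{t3}
Let $p>2$. The inequality
\begin{equation}\label{lt}
\sum_{\la\in\sigma_d(J),\ d(\la)\le1}\varphi(\la)\le C\|J-J_0\|_p^p
\end{equation}
holds for all one-sided (or all two-sided) Jacobi matrices if and only if
\begin{equation}\label{test}
\sup_{0<t\le1}\ t^{-p}\int_{d(\la)=t}\frac{\varphi(\la)}{|\la^2-4|^{1/2}}\,|d\la|<\infty .
\end{equation}
For every $p>1$, if \eqref{test} fails, then the sum in \eqref{lt} diverges for
some $J\in J_0+\css_p$ of either kind.
\end{theorem}

\begin{proof}
Let $I_k$ be the integral in \eqref{test} for $t=2^{-k}$. The eigenvalues with
$2^{-k-1}<d\le2^{-k}$ contribute at most $C2^k\nu_kI_k$ to the sum. So \eqref{test}
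and Theorem \ref{t2} imply \eqref{lt}.

Suppose that \eqref{test} fails. Choose a rapidly increasing sequence $k_j$ with
$I_{k_j}\ge2^{j-k_jp}$. Passing to a subsequence and conjugating if necessary, we
may assume that the upper half of each curve $d=2^{-k_j}$ carries at least half of
the integral. Divide that half into arcs of length comparable to $2^{-k_j}$. On
each arc put $\lceil2^{k_j(p-1)-j}/s\rceil$ copies of its midpoint, with $s$ taken
at that point. The resulting sequence $\Lambda$ has
$\nu_{k_j}\le C2^{k_j(p-1)-j}$, and it satisfies \eqref{count}. By Theorems
\ref{t2} and \ref{t1}, it is the discrete spectrum of a matrix of either kind. Each
curve contributes at least a fixed positive amount to $\sum\varphi(\la)$.
\end{proof}

For example, let $\varphi=d^ps^{-1}\phi(\log(1+s^2/d))$, where $\phi$ is continuous
and monotone, and $\phi(x+1)\asymp\phi(x)$. Then \eqref{test} means that $\phi$ is
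integrable, which agrees with \cite{bp}. Condition \eqref{count} is strictly
stronger than the finiteness of these sums. Thus, for $p>2$, a sequence $iy_j$ with
$y_j\downarrow0$ is a discrete spectrum exactly when $\sum y_j^{p-1}<\infty$,
whereas the sums above are finite as soon as $\sum y_j^p<\infty$. At the endpoints,
\eqref{stolz} and \eqref{count} show that, for every $p>1$, a sequence approaching
$\pm2$ nontangentially is a discrete spectrum exactly when
$\sum|\la^2-4|^{p-1/2}<\infty$.

The restriction $p>2$ in Theorem \ref{t2} cannot be relaxed. By Theorem \ref{t1},
the image of every Blaschke sequence in $\bd\setminus\{0\}$ is a discrete spectrum.
For $p<2$, the sequence with $\lceil2^k/k^2\rceil$ points at $i2^{-k}$ is of this
kind and violates \eqref{count}. For $p=2$ we use a theorem of Hayman--Korenblum
\cite{hako}: the zeros on a radius of all functions with $\log|f(z)|\le k(|z|)$
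satisfy the Blaschke condition if and only if
$\int_0^1\sqrt{k(x)/(1-x)}\,dx<\infty$. The majorant
$k(x)=(1-x)^{-1}\log^{-2}(e^2/(1-x))$ fails this test, and the corresponding
functions belong to $\ca_2$ after division by a power of $z$. So there is a
two-sided matrix with $J-J_0\in\css_2$ which has eigenvalues $iy_j$,
$y_j\downarrow0$, with $\sum y_j=\infty$.

Three questions are not settled here. The case $p=1$ is not covered. For
$1<p\le2$, we have no purely geometric description of the zero sets of $\ca_p$.
Finally, the two-sided matrix constructed above is a direct sum, and we do not know
whether one-sided matrices suffice for sequences that meet both half-planes.

\end{document}
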